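\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{prf}{\noindent{\bf Proof.}\ }{\hfill$\Box$\medskip}
\newcommand{\CR}{\mathit{CR}}
\newcommand{\fin}{\mathit{fin}}
\newcommand{\Ex}{\mathbf{E}}

\title{\bf Approximation Below the Harmonic Bound for\\
Weighted $k$-Set Cover and\\ Quasi-Bipartite Steiner Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One randomized algorithm achieves ratio $H_k-1/8$ for weighted set cover with
sets of size at most $k$, and ratio $1.205$ for the Steiner Tree Problem in
quasi-bipartite graphs. The earlier bounds were $H_k-o(1)$ and
$73/60+\varepsilon$.
\end{abstract}

\section{Introduction}

Many Steiner tree algorithms repeatedly select a star and collapse it. Their
analyses charge the shared part of an optimal star a harmonic number
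$H_m=1+\frac12+\dots+\frac1m$. For quasi-bipartite graphs this gives the ratio
$\max_m (m+H_m)/(m+1)=73/60\approx1.217$, up to an additive $\varepsilon$
\cite{BGRS} (see also \cite{GHNP}), which superseded the $1.279$ of Robins and
Zelikovsky \cite{RZ}. For weighted $k$-set cover it gives Chv\'atal's ratio
$H_k$ \cite{C}. The latter was lowered to $H_k-\Omega(k^{-8})$ by Hassin and
Levin \cite{HL}, and to $H_k-\Omega(\log^2k/k)$ by Gupta, Lee and Li
\cite{GLL}. Both savings vanish as $k$ grows. Trevisan \cite{T} showed that
ratio $\ln k-O(\ln\ln k)$ is NP-hard.

With unit weights a constant can be saved: one stops the greedy selection when
only small sets remain and treats those by matching \cite{GHY,DF}. The $5/4$
algorithm of Berman, Karpinski and Zelikovsky for distances one and two
\cite{BKZ} likewise switches to an exact selection of 3-stars. With arbitrary
weights the greedy algorithm has no such moment, because light sets are
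exhausted before heavy ones are touched.

We obtain a constant saving for arbitrary weights. If stars are drawn from a
linear program, as in \cite{BGRS}, every optimal star is eroded at the same
guaranteed rate, whatever its weight, so a common moment for switching exists.
The erosion may still avoid the sizes on which matching is efficient, and we
counter this by making the moment random. We use the bookkeeping of
\cite{BKZ}, with a reference solution, a potential and a balance, and the exact
algorithms of \cite{AK} and \cite{IK}.

We do not improve the ratio for general graphs, or for all instances with
distances one and two. Our guarantees hold in expectation and are relative to
the integer optimum.

\section{Definitions and Notation}

In {\em weighted $k$-set cover} we are given sets of size at most $k$ with
nonnegative weights, and we look for a cover of their union with minimum total
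weight.

In the {\em Steiner Tree Problem} we are given a graph with nonnegative edge
costs and a set $R$ of terminals, and we look for a cheapest tree that contains
$R$. The graph is {\em quasi-bipartite} if every edge has a terminal end. This
class includes the instances with distances one and two in which no two
non-terminals are at distance one, since a connection of length two can always
be moved to a pair of terminals.

In both problems the algorithm builds a partial solution from {\em pieces}, and
a piece $C$ has a cost $c(C)$. Adding $C$ to the partial solution, or
{\em collapsing} it, changes the residual instance $I$ into an instance $I/C$
with fewer uncovered elements or fewer terminals. An instance is {\em solved}
if nothing remains to be covered or connected.

A {\em reference solution} is a solution of the residual instance that is used
only in the analysis. It consists of {\em stars}. Star $i$ has a {\em hub} of
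weight $h_i\ge0$ and $m_i$ {\em tokens}, and a token $e$ has a weight
$w_e\ge0$. A hub is paid for as long as its star has a token. Thus, if $W$ is
the total weight of the tokens, the cost of the reference solution is
\[
\CR=W+\sum_{i:\,m_i\ge1}h_i .
\]

For a function $f$ on the nonnegative integers we write
$\Delta f(m)=f(m)-f(m-1)$, and we call $f$ concave if $\Delta f$ is
nonincreasing. By $B(m,p)$ we denote a binomial random variable with $m$ trials
and success probability $p$.

\section{Analyzing Random Selection}
\label{random}

This section presents the algorithm and the method of analysis, and applies
them to set cover. Steiner trees are treated in Section~\ref{steiner}. The
algorithm repeats two steps until the residual instance $I$ is solved.

\begin{center}
\fbox{\parbox{5.2in}{
\begin{description}
\item[Finishing:] Compute a solution of $I$ that uses only small pieces. Record
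its union with the partial solution as a {\em candidate}, and leave the partial
solution unchanged.
\item[Selection:] Compute an optimum $x$ of a linear relaxation of $I$, and let
$X=\sum_Cx_C$. Draw a piece $C$ with probability $x_C/X$ and collapse it.
\end{description}
}}
\end{center}

The complete solution reached at the end is also a candidate, and the cheapest
candidate is returned. Let $\fin(I)$ be the cost of the solution of $I$
computed by Finishing.

For each problem we will find a constant $\lambda\ge1$ and a function $\varphi$
with $\varphi(0)=0$ such that every unsolved residual instance $I$ and every
reference solution of $I$ satisfy the following conditions.

\begin{itemize}
\item[(a)] $\sum_Cx_C\,c(C)\le\lambda\,\CR$.
\item[(b)] For any nonnegative values $u_e$ of the tokens there are sets $D_C$
of tokens such that deleting $D_C$ leaves a reference solution of $I/C$, and
$\sum_Cx_C\,u(D_C)\ge\sum_eu_e$.
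\item[(c)] $\fin(I)\le W+\sum_ih_i\,\varphi(m_i)$.
\end{itemize}

The function $\varphi$ will not be concave, so it cannot serve as a potential.
We replace it as follows. A pair $(\kappa,g)$ is {\em admissible} if
$\kappa>0$, the function $g$ is nondecreasing and concave, $g(0)=0$, and
\begin{equation}\label{adm}
m\,\Delta g(m)\ \ge\ 1+\kappa\,\bigl(\varphi(m)-g(m)\bigr)
\qquad\mbox{for all }m\ge1 .
\end{equation}
For an admissible pair and $t\ge0$ we put $p=e^{-t}$ and
\begin{equation}\label{V}
V_t(m)=\int_p^1\frac{1-(1-z)^m}{z}\,dz+\Ex\,g\bigl(B(m,p)\bigr).
\end{equation}

\begin{lemma}\label{props}
The function $V_t$ is nondecreasing and concave, $V_t(0)=0$, and $V_0=g$. For
$m\ge1$,
\begin{equation}\label{ode}
\frac{d}{dt}V_t(m)=1-m\,\Delta V_t(m).
\end{equation}
Moreover, with $B=B(m,p)$,
\begin{equation}\label{saving}
H_m-V_t(m)=\Ex\,\bigl[H_B-g(B)\bigr]
=\int_0^p\frac{1-(1-z)^m}{z}\,dz-\Ex\,g(B).
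\end{equation}
\end{lemma}

\begin{prf}
Let $G(m)=\Ex\,\Delta g\bigl(B(m-1,p)+1\bigr)$. This quantity is nonnegative
and nonincreasing in $m$. Conditioning on the last trial gives
\[
\Delta V_t(m)=\int_p^1(1-z)^{m-1}dz+p\,G(m)=\frac{(1-p)^m}{m}+p\,G(m),
\]
so $V_t$ is nondecreasing and concave. The derivative of $\Ex\,g(B(m,p))$ with
respect to $p$ is $m\,G(m)$, and $dp/dt=-p$. Hence the left side of (\ref{ode})
equals $1-(1-p)^m-mp\,G(m)$, which is the right side. Finally,
$H_j=\int_0^1\frac{1-(1-z)^j}{z}dz$ and $\Ex(1-z)^B=(1-pz)^m$. Therefore
$\Ex\,H_B=\int_0^p\frac{1-(1-z)^m}{z}dz$, and (\ref{saving}) follows.
\end{prf}

The {\em potential} of a reference solution is
\[
P_t=W+\sum_ih_i\,V_t(m_i).
\]

\begin{lemma}\label{main}
Assume (a), (b) and (c), and let $(\kappa,g)$ be admissible. For every
reference solution of the input and every $t\ge0$, the expected cost of the
returned solution is at most $\lambda P_t$.
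\end{lemma}

\begin{prf}
We attach a clock to the algorithm. In an unsolved instance, Selection takes
place after an exponential waiting time with rate $X$, so piece $C$ is selected
at rate $x_C$. This does not change the distribution of the sequence of
selections. We stop the clock at time $t+\xi$, where $\xi$ is an independent
exponential variable with rate $\kappa$, and take the candidate that is current
at that moment. Let $J_t(I)$ be its expected cost when we start from $I$ with
an empty partial solution. The algorithm returns the cheapest candidate, so it
suffices to show that $J_t(I)\le\lambda P_t$.

We prove this for all $t$ and all reference solutions of $I$, by induction on
the number of uncovered elements or terminals. If $I$ is solved, then
$J_t(I)=0$. Otherwise, conditioning on the first event gives
\begin{align}
(X+\kappa)\,J_0(I)&=\sum_Cx_C\bigl(c(C)+J_0(I/C)\bigr)+\kappa\,\fin(I),
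\label{J0}\\
\frac{d}{dt}J_t(I)&=\sum_Cx_C\bigl(c(C)+J_t(I/C)\bigr)-X\,J_t(I).
\label{Jt}
\end{align}

Fix $t$ and give a token $e$ of star $i$ the value
$u_e=w_e+h_i\,\Delta V_t(m_i)$. Because $V_t$ is concave, deleting a set $D$ of
tokens lowers $P_t$ by at least $u(D)$. Take the sets $D_C$ from (b). By
induction, $J_t(I/C)\le\lambda(P_t-u(D_C))$. Together with (a) and (b) this
yields
\begin{equation}\label{step}
\sum_Cx_C\bigl(c(C)+J_t(I/C)\bigr)\ \le\ \lambda\,(XP_t-b_t),
\end{equation}
where the {\em balance} of Selection is
\[
b_t=\sum_eu_e-\CR=\sum_{i:\,m_i\ge1}h_i\bigl(m_i\,\Delta V_t(m_i)-1\bigr).
\]

First let $t=0$. By (\ref{adm}) and (c),
\[
b_0\ \ge\ \kappa\sum_ih_i\bigl(\varphi(m_i)-g(m_i)\bigr)
\ \ge\ \kappa\bigl(\fin(I)-P_0\bigr).
\]
We insert this and (\ref{step}) into (\ref{J0}). Since $\lambda\ge1$, we get
$(X+\kappa)J_0(I)\le\lambda(X+\kappa)P_0$.

For general $t$, equation (\ref{ode}) says that $dP_t/dt=-b_t$. So (\ref{Jt})
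and (\ref{step}) give
\[
\frac{d}{dt}\bigl(J_t(I)-\lambda P_t\bigr)\ \le\
-X\bigl(J_t(I)-\lambda P_t\bigr).
\]
Thus $e^{Xt}(J_t(I)-\lambda P_t)$ is nonincreasing, and it is nonpositive at
$t=0$.
\end{prf}

The numbers $t$ and $\kappa$ and the function $g$ occur only in the analysis.
The algorithm does not need them.

We turn to weighted set cover. The pieces are the sets that contain an
uncovered element, and the cost of a piece is its weight. The relaxation
minimizes $\sum_Cx_C\,c(C)$ subject to $x\ge0$ and $\sum_{C\ni v}x_C\ge1$ for
every uncovered element $v$.

A reference solution is a cover in which every uncovered element is assigned to
one set that contains it. Each set of this cover is a star. Its hub has the
weight of the set, and its tokens are the elements assigned to it, with weight
zero. Condition (a) holds with $\lambda=1$. Condition (b) holds when $D_C$ is
the set of uncovered elements of $C$.

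For Finishing we use the {\em simplex matching} theorem of Anshelevich and
Karagiozova \cite{AK}. Consider a hypergraph with edges of size two and three
and nonnegative costs $d$. Suppose that for each edge $\{a,b,f\}$ its three
pairs are also edges, and that
\[
d(\{a,b\})+d(\{b,f\})+d(\{a,f\})\ \le\ 2\,d(\{a,b,f\}).
\]
Then a perfect matching of minimum cost can be found in polynomial time.

\begin{lemma}\label{simplex}
Finishing can be performed in polynomial time so that (c) holds with
$\varphi(m)=\max\{1,m/2\}$ for $m\ge1$.
\end{lemma}

\begin{prf}
Let $U$ be the set of uncovered elements. For $A\subseteq U$ let $\omega(A)$ be
the least weight of a set that contains $A$, if there is one. We form a
hypergraph on $U$ and $|U|+2$ dummy vertices, with the following edges.
\begin{itemize}
\item A pair $A\subseteq U$ costs $\omega(A)$, and a triple $A\subseteq U$
costs $\frac32\omega(A)$, whenever $\omega(A)$ is defined.
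\item An element $v\in U$ together with any dummy costs $\omega(\{v\})$.
\item All pairs and triples of dummies cost zero.
\end{itemize}
The hypothesis of \cite{AK} holds because $\omega$ is monotone. We compute a
minimum cost perfect matching, and for each of its edges that meets $U$ we take
the corresponding cheapest set. This covers $U$ at no more than the cost of the
matching.

It remains to exhibit a cheap perfect matching. If $m_i\ge2$, we split the
tokens of star $i$ into pairs and triples, at a cost of at most $h_im_i/2$. If
$m_i=1$, we match the token with a dummy, at a cost of at most $h_i$. At least
two dummies are left, and they can be split into pairs and triples.
\end{prf}

We choose $\kappa=3/2$, $g(0)=0$, and
\[
g(m)=0.7+0.3\,m\qquad(m\ge1).
\]
The increments of $g$ are $1,0.3,0.3,\ldots$, so $g$ is concave. For $m=1$ both
sides of (\ref{adm}) equal $1$. For $m\ge2$ the left side is $0.3\,m$ and the
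right side is $0.3\,m-0.05$. Hence the pair is admissible.

\begin{lemma}\label{eighth}
For every $k\ge2$ there is a $t\ge0$ with $V_t(k)\le H_k-1/8$.
\end{lemma}

\begin{prf}
For $k=2,3,4$ we take $t=0$. The values $1.3$, $1.6$ and $1.9$ of $g$ are below
$H_k-1/8$.

For $k\ge5$ let $\mu=8/3$, and choose $t$ so that $1-p=e^{-\mu/k}$. By
(\ref{saving}), with the substitution $1-z=e^{-y/k}$,
\[
H_k-V_t(k)=\int_0^\mu\frac{1-e^{-y}}{k\,(e^{y/k}-1)}\,dy
-0.7\,(1-e^{-\mu})-0.3\,k\,(1-e^{-\mu/k}).
\]
For $s>0$ we have $1/(e^s-1)\ge1/s-1/2$ and $1-e^{-s}\le s-s^2/2+s^3/6$.
Therefore $H_k-V_t(k)\ge A_1+A_2/k$, where
\begin{align*}
A_1&=\int_0^\mu\frac{1-e^{-y}}{y}\,dy-0.7\,(1-e^{-\mu})-0.3\,\mu,\\
A_2&=0.15\,\mu^2-\frac{0.05\,\mu^3}{k}-\frac{\mu-1+e^{-\mu}}{2}.
\end{align*}
For $k\ge5$ we have $A_2\ge1.0666-0.1897-0.8681>0$. The integral in $A_1$
equals $\gamma+\ln\mu+\int_\mu^\infty e^{-y}\,dy/y$, where $\gamma$ is Euler's
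constant, and the last integral is at least $e^{-\mu}/(\mu+1)$. Thus
\[
A_1\ \ge\ 0.5772+0.9808+0.0189-0.6514-0.8\ =\ 0.1255\ >\ 1/8 .
\]
\end{prf}

Take an optimum cover as the reference solution. Then $W=0$ and $m_i\le k$ for
all $i$. Since $V_t$ is nondecreasing, $P_t$ is at most $V_t(k)$ times the
optimum. Lemmas \ref{main} and \ref{eighth} now give our first result. Its
statement about $k=3$ follows from Lemma~\ref{simplex} alone, applied to the
first candidate.

\begin{theorem}\label{cover}
For every $k\ge2$, the algorithm has expected approximation ratio at most
$H_k-1/8$ for weighted $k$-set cover. Its running time is polynomial in the
input size, with an exponent that does not depend on $k$. For $k=3$ the ratio
is at most $3/2$.
\end{theorem}

\section{A 1.205 Approximation Algorithm for Quasi-Bipartite Graphs}
\label{steiner}

Let $K=2000$. A piece is now either an edge between two terminals, or a
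non-terminal {\em center} with edges, called {\em legs}, to between $2$ and
$K+1$ distinct terminals. We also write $C$ for the set of terminals of a piece
$C$.

To collapse a piece we add its edges to the partial solution and identify its
terminals. We discard loops and keep parallel edges. The center remains
available as a non-terminal, so the residual graph is again quasi-bipartite.

We use the directed component relaxation of \cite{BGRS}. Fix a terminal $r$.
There is a variable $x_{C,s}\ge0$ for each piece $C$ and each {\em sink}
$s\in C$, and we put $x_C=\sum_sx_{C,s}$. We minimize $\sum_Cx_C\,c(C)$ subject
to
\begin{equation}\label{cut}
\sum_{(C,s):\ C\cap U\ne\emptyset,\ s\notin U}x_{C,s}\ \ge\ 1
\qquad\mbox{for all nonempty }U\subseteq R-\{r\}.
\end{equation}
There are polynomially many variables, and the constraints can be separated by
minimum cut computations, so the program is solvable in polynomial time
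\cite{BGRS}. The two steps of Section~\ref{random} become the following.

\begin{center}
\fbox{\parbox{5.2in}{
\begin{description}
\item[Finishing:] Find a cheapest spanning hypertree of the terminals that
consists of pieces with two or three terminals, and record the resulting
candidate.
\item[Selection:] Solve the relaxation (\ref{cut}), draw a piece $C$ with
probability proportional to $x_C$, and collapse it.
\end{description}
}}
\end{center}

A {\em spanning hypertree} is a family of pieces that connects $R$ and
satisfies $\sum(|C|-1)=|R|-1$.

\subsection{Preliminary to the Analysis}

Take an optimum Steiner tree whose leaves are terminals, and cut it at all
terminals. Because the graph is quasi-bipartite, each resulting part is either
an edge between two terminals or a non-terminal with at least two legs. The
parts are the stars of the initial reference solution.

An edge between two terminals is a star with one token, namely that edge, and
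with a hub of weight zero. In any other part the cheapest leg is the hub and
the remaining legs are the tokens. The weight of a hub or token is its edge
cost. In both cases
\begin{equation}\label{hub}
w_e\ \ge\ h_i\qquad\mbox{for every token $e$ of star $i$.}
\end{equation}

We assign to each token a {\em link} between two terminals. The link of a leg
joins the terminal of that leg to the terminal of its hub. An edge between two
terminals is its own link. The links form a spanning tree $L$ on the terminals.

By a reference solution of a residual instance we mean a system of such stars
that satisfies (\ref{hub}) and whose links form a spanning tree on the current
terminals. For $j\ge1$ we can {\em split it at $j$}. This means that we divide
the tokens of star $i$ into $\lceil m_i/j\rceil$ groups of size at most $j$ and
give each group its own copy of the hub. The result is a spanning hypertree of
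pieces with at most $j+1$ terminals, and its cost is
\begin{equation}\label{split}
W+\sum_ih_i\,\lceil m_i/j\rceil .
\end{equation}

\subsection{Analysis of Selection}

\begin{lemma}\label{condab}
Conditions (a) and (b) hold with $\lambda=1+1/K$.
\end{lemma}

\begin{prf}
Split the reference solution at $K$. In each resulting piece choose as the sink
the terminal that is closest to $r$ in the hypertree, and set the corresponding
variable to $1$. From any terminal of $U$ we can follow sinks to $r$, and at
some point we leave $U$. So (\ref{cut}) is satisfied. By (\ref{split}) and
(\ref{hub}), the cost of this solution is at most
$\CR+\sum_ih_im_i/K\le\CR+W/K$. This proves (a).

Condition (b) is the Bridge Lemma of \cite{BGRS}, and we include its proof.
Regard $u$ as a weight function on the links. For a piece $C$, identify the
terminals of $C$ in $L$ and take a minimum weight spanning tree of the
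resulting graph. Let $D_C$ consist of the tokens whose links are not in that
tree. Deleting $D_C$ leaves a reference solution of $I/C$.

For $\theta\ge0$ let $\Pi_\theta$ be the partition of $R$ into the components
formed by the links of weight at most $\theta$. Let $n_\theta(C)$ be the number
of its parts that meet $C$. Identifying the terminals of $C$ lowers the number
of parts by $n_\theta(C)-1$. By Kruskal's algorithm,
\[
\sum_eu_e=\int_0^\infty\bigl(|\Pi_\theta|-1\bigr)\,d\theta ,
\qquad
u(D_C)=\int_0^\infty\bigl(n_\theta(C)-1\bigr)\,d\theta .
\]
Add the constraints (\ref{cut}) for the parts of $\Pi_\theta$ that do not
contain $r$. A variable $x_{C,s}$ occurs at most $n_\theta(C)-1$ times, since
it does not occur for the part that contains $s$. Hence
$\sum_Cx_C(n_\theta(C)-1)\ge|\Pi_\theta|-1$. Integration over $\theta$ gives
(b).
\end{prf}

\subsection{Analysis of Finishing}

We rely on the following theorem of Iwata and Kobayashi \cite{IK}. Suppose that
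a matroid is represented over a finite field and that its ground set is
partitioned into weighted pairs. Then one can find in polynomial time a minimum
weight base that is a union of pairs, or decide that none exists. The use of
matroid parity for Steiner components with three terminals goes back to
\cite{PS}.

\begin{lemma}\label{condc}
Finishing can be performed in polynomial time, and (c) holds with
$\varphi(m)=\lceil m/2\rceil$.
\end{lemma}

\begin{prf}
We try every possible number $q$ of pieces with two terminals. For a given $q$
we take the direct sum of a graphic matroid on the terminals and a uniform
matroid of rank $q$. Both can be represented over a prime field of polynomial
size. A piece with terminals $a,b,f$ contributes the pair of edges $ab$ and
$af$. A piece with terminals $a,b$ contributes the edge $ab$, paired with a new
element of the uniform matroid. The weight of a pair is the cost of its piece.

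The bases that are unions of pairs are exactly the spanning hypertrees with $q$
pieces of two terminals. Thus \cite{IK} finds a cheapest spanning hypertree.
Splitting the reference solution at $2$ and using (\ref{split}) gives (c).
\end{prf}

\subsection{Analysis of the Potential}

We choose $\kappa=0.6$ and
\[
g(0)=0,\quad g(1)=1,\quad g(2)=1.385,\quad
g(m)=0.923+0.281\,m\quad(m\ge3).
\]
The increments of $g$ are $1,\ 0.385,\ 0.381,\ 0.281,\ 0.281,\ldots$, so $g$ is
nondecreasing and concave. For small $m$ the two sides of (\ref{adm}) are as
follows.
\[
\begin{array}{l|cccc}
m&1&2&3&4\\ \hline
\mbox{left side}&1&0.770&1.143&1.124\\
\mbox{right side}&1&0.769&1.1404&0.9718
\end{array}
\]
For $m\ge5$ we use $\lceil m/2\rceil\le(m+1)/2$. The right side is then at most
$0.7462+0.1314\,m$, which is at most $0.281\,m$. Hence $(\kappa,g)$ is
admissible.

\begin{lemma}\label{ratio}
For $t=\ln2$ and every $m\ge1$ we have $V_t(m)\ge1$ and
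\[
\frac{m+V_t(m)}{m+1}\ \le\ 1.2043 .
\]
\end{lemma}

\begin{prf}
We have $V_t(1)=1$, and $V_t$ is nondecreasing. Since $p=1/2$, equation
(\ref{saving}) reads
\[
V_t(m)=H_m-2^{-m}\sum_{j=0}^m\binom mj\bigl(H_j-g(j)\bigr).
\]
The difference $H_j-g(j)$ is zero for $j=0,1$. For $j=2,\ldots,6$ it equals
$1/3000$ times
\[
345,\quad 202,\quad 109,\quad -134,\quad -477 ,
\]
respectively. This gives the following values, rounded upwards.
\[
\begin{array}{c|cccccc}
m&1&2&3&4&5&6\\ \hline
V_t(m)&1&1.4713&1.7818&2.0212&2.2221&2.4002\\
(m+V_t(m))/(m+1)&1&1.1571&1.1955&1.2043&1.2037&1.2001
\end{array}
\]
For $m\ge7$ we use that $g(j)\le0.923+0.281\,j$ for all $j\ge0$. By (\ref{V}),
\[
V_t(m)\ \le\ \ln2+0.923+0.1405\,m\ \le\ 1.617+0.1405\,m .
\]
The fraction $(1.617+1.1405\,m)/(m+1)$ decreases with $m$, and it is below
$1.2001$ for $m=7$.
\end{prf}

Consider a star of the initial reference solution with a hub of weight $h$ and
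$m$ tokens of total weight $w$. It contributes $w+h$ to the optimum and
$w+h\,V_t(m)$ to $P_t$. By (\ref{hub}) we have $w\ge mh$. Since $V_t(m)\ge1$,
Lemma~\ref{ratio} gives
\[
w+h\,V_t(m)\ \le\ \frac{m+V_t(m)}{m+1}\,(w+h)\ \le\ 1.2043\,(w+h).
\]
So $P_t$ is at most $1.2043$ times the optimum. By Lemmas \ref{main},
\ref{condab} and \ref{condc}, the expected cost of the returned solution is at
most $1.0005\cdot1.2043<1.205$ times the optimum. There are fewer than $|R|$
selections, and each step takes polynomial time. We have proved our second
result.

\begin{theorem}\label{tree}
The Steiner Tree Problem in quasi-bipartite graphs with arbitrary nonnegative
edge costs has a randomized polynomial time algorithm with expected
approximation ratio at most $1.205$.
\end{theorem}

\end{document}
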